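\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cas}{\operatorname{Cas}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\fp}{\mathfrak p}

\begin{document}

\title{On Hopf Algebras of Dimension $mp$}
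\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Main theorem}

By Sylow's theorems, a group of order $mp$, where $p>m$ is a prime, has a
normal subgroup of order $p$. Complex Hopf algebras of dimension $mp$ have so
far been treated only for special $m$. Zhu settled $m=1$ \cite{z}, and Ng
settled $m=2$ \cite{n1}. For odd prime $m$, semisimplicity was proved by
Etingof and Gelaki when $m<p\le 2m+1$ \cite{eg1}, by Ng when $m<p\le 4m+11$
\cite{n2}, and recently by Zhen, Liu and Yu for all $p\ne m$ \cite{zly}. There
are partial results for $m=4$ \cite{cn} and $m=8$ \cite{nw}. Semisimple Hopf
algebras are accessible when $m$ is a prime power or a product of two primes
\cite{eno}. Andruskiewitsch asked whether all Hopf algebras of square-free
dimension are semisimple (\cite{a}, Question 6.5); the answer is positive for
quasitriangular ones \cite{byz}.

We prove a Sylow type theorem for arbitrary $m$, with no assumption on
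semisimplicity or on grouplike elements. We write $D(H)$ for the Drinfeld
double of $H$.

\begin{theorem}\label{main}
Let $m$ be a positive integer, $p>81m^4$ a prime, and $H$ a complex Hopf
algebra of dimension $mp$.

(i) $\Rep(D(H))$ contains a Tannakian subcategory $\Rep(\Z_p\rtimes\Z_e)$,
where $e$ divides $\gcd(m,p-1)$ and $\Z_e$ acts faithfully on $\Z_p$.

(ii) Either $H$ or $H^*$ has a quotient Hopf algebra
$\C[\Z_p\rtimes\Z_{e'}]$, where $e'$ divides $e$.
\end{theorem}

\begin{corollary}\label{c1}
If in addition $\gcd(m,p-1)=1$, then $H$ or $H^*$ has a central grouplike
element of order $p$. Hence it is a central extension of a Hopf algebra of
dimension $m$.
\end{corollary}

\begin{corollary}\label{c2}
Let $m$ be square-free and $p>81m^4$ a prime. If all Hopf algebras of
dimension dividing $m$ are semisimple, then so are all those of dimension
dividing $mp$. In particular, if $p_1<\dots<p_k$ are primes with
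$p_i>81(p_1\cdots p_{i-1})^4$ for $i\ge3$, then every Hopf algebra of
dimension $p_1\cdots p_k$ is semisimple.
\end{corollary}

The dimensions covered by Theorem \ref{main} have density $\log(5/4)>1/5$
among the positive integers. As far as we know, the theorem is new even for
semisimple $H$. The group algebra of $PSL_2(\mathbb F_p)$ shows that $p$ must
exceed some positive power of $m$. The quotient in (ii) need not come from a
normal Hopf subalgebra, as there are simple Hopf algebras of dimension $12p$
\cite{gn}. We do not expect our bound to be optimal, and we do not settle the
square-free question in general.

The proof is modelled on Brauer's theory of blocks of defect one \cite{b}. We
construct an $S$-matrix on the Grothendieck ring of a double, and compute its
$p$-part on the characters congruent to the dimension modulo $p$. These
characters include two exceptional families. The product formula shows that
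the formal dimension is constant on one of them, and this family yields the
Tannakian subcategory.

\section{Proof of the main theorem}

We denote antipodes by $\cS$ and projective covers by $P(Z)$, and we use the
same letter for a module and its character. Recall that the eigenvalues of $Z$
on the Grothendieck ring have absolute value at most $\dim Z$.

For a finite dimensional Hopf algebra $L$, define $r_L\in L$ by letting
$f(r_L)$ be the trace of right multiplication by $f$ on $L^*$. It is
cocommutative. The tensor product of a free module with any module is free, so
$r_L/\dim L$ is an idempotent, and $gr_L=r_L$ for grouplike $g$.

For a grouplike element $g$ of $L$ or $L^*$, let $\Ad g$ be the automorphism
of $L$ given by conjugation in $D(L)$. By \cite{r2}, the 1-dimensional
$D(L)$-modules are the pairs of grouplike elements $\gamma\in L^*$, $g\in L$
with $\Ad\gamma\Ad g=1$. The squared braiding with this module is given by
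$\gamma g$, and every central grouplike element of $D(L)$ arises in this way.

By \cite{r1} and \cite{nz}, $\cS^4=\Ad\gamma\Ad g$ on $H$, where
$\gamma\in H^*$ and $g\in H$ are grouplike of order dividing $mp$. Write
$\gamma=\beta^2\gamma'$ and $g=l_0^2g'$, where $\beta,\gamma'$ are powers of
$\gamma$, $l_0,g'$ are powers of $g$, and $\beta^p$, $l_0^p$, $\gamma'^m$,
$g'^m$ are trivial. The automorphism $\psi=\cS^2(\Ad\beta\Ad l_0)^{-1}$
satisfies $\psi^2=\Ad\gamma'\Ad g'$. Let $\hat\psi$ be a grouplike element of
order $2m$ acting on $H$ by $\psi$, and put
$$
K=H\rtimes\langle\hat\psi\rangle,\qquad n=\dim K=2m^2p,\qquad D=D(K),\qquad
l=\hat\psi l_0 .
$$
Extend $\beta,\gamma'$ to $K$ by $\hat\psi\mapsto1$. Let
$\cR=\sum h_i\otimes h^i\in K\otimes K^*$ be the $R$-matrix of $D$.
Conjugation by $\kappa=\beta l$ agrees with $\cS^2$ on $K$ and preserves $\cR$,
so it agrees with $\cS^2$ on $D$. As $D$ is also unimodular, it is a symmetric
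algebra. Let $\pi$ be a faithful character of $\langle\hat\psi\rangle$,
regarded as a $D$-module on which $H$ and $K^*$ act trivially.

\begin{lemma}\label{cover}
(i) Every orbit of the group of 1-dimensional $D$-modules on the simple
$D$-modules has size divisible by $m^2$.

(ii) A fusion subcategory of $\Rep(D)$ which centralizes $\pi$, and contains
no nontrivial power of $\pi$, embeds in $\Rep(D(H))$ as a braided subcategory.
\end{lemma}

\begin{proof}
(i) Let $Y=(\gamma'^{-1},\hat\psi^2g'^{-1})$. Send a 1-dimensional module to
the pair of its squared braidings with $\pi$ and $Y$. All stabilizers lie in
the kernel of this homomorphism. The images of $\pi$ and $Y$ are $(1,\zeta)$
and $(\zeta,*)$, where $\zeta$ has order $m$.

(ii) The modules centralizing $\pi$ are the
$D(H)\rtimes\langle\hat\psi\rangle$-modules. Restriction to $D(H)$ is braided
and preserves semisimplicity, and
$\Hom_{D(H)}(E,E')=\bigoplus_i\Hom_D(\pi^i,E'\otimes E^*)$.
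\end{proof}

Let $CF\subset D^*$ be the algebra of trace functions, $V\subset CF$ the span
of the characters, and $I\subset V$ the ideal spanned by the projective ones.
Coordinates, integrality and Galois conjugation on $V$ refer to the basis of
simple modules. An element of $V$ also denotes multiplication by it. The
Drinfeld map
$$
\Phi:D^*\to D,\qquad \Phi(f)=(\id\otimes f)((1\otimes\kappa)\cR_{21}\cR),
$$
is bijective, maps $CF$ onto the center, and satisfies
$\Phi(f'f)=\Phi(f')\Phi(f)$ for $f\in CF$ \cite{dr}. For a block $x$ of $D$
with unit $1_x$, put $\epsilon_x=\Phi^{-1}(1_x)$, and let $\chi_x(f)$ be the
eigenvalue of $\Phi(f)$ on this block. Then
\begin{equation}\label{reg}
\textstyle\sum_x\chi_x(f)\dim(1_xD)=f(r_D),\qquad f\in CF.
\end{equation}

\begin{lemma}
One has $\epsilon_x\in V$. Thus the $\chi_x$ are the distinct characters of
$V$.
\end{lemma}

\begin{proof}
We have $CF=V\oplus J$, where $J$ consists of the trace functions vanishing on
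all idempotents. Every primitive idempotent of $D\otimes D$ is conjugate to a
tensor product of idempotents, so $J$ is an ideal. Its elements vanish on
$r_D$, so by \eqref{reg} it contains no nonzero idempotent. Hence $J$ is
nilpotent, and all idempotents of the commutative algebra $CF$ lie in $V$.
\end{proof}

Let $0$ be the block with $\chi_0=\dim$. Then $\epsilon_0=R/n^2$, where $R$ is
the regular character, and $\epsilon_0V=\C R$. The twist of $D$ is the central
element $\theta$ given by $\theta^{-1}=\kappa^{-1}\sum\cS(h^i)h_i$. Its
eigenvalue $\theta_x$ on the block $x$ is a root of unity \cite{eg2}. Fix a
multiple $M$ of $p$ such that all $\theta_x^M=1$, and write $M=qM'$, where $q$
is the $p$-part. Let $\Pi_x$ be the projection of $V$ onto the span of the
simple modules in $x$, and put
$$
T=\sum_x\frac{\theta_x}{\theta_0}\Pi_x,\qquad
U=\sum_x\frac{\theta_x}{\theta_0}\epsilon_x,\qquad S=TUT.
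$$
For a prime $\ell$, the subscripts $\ell$ and $\ell'$ denote the $\ell$-part
and the prime to $\ell$ part of $T$ or $U$. For $X\in V$ define an operator
$X^\circ$ on $CF$ by $(X^\circ f)(h)=f(\Phi(X)h)$. On $V$ it equals
$\sum\chi_x(X)\Pi_x$.

For modules $X,Z$ and $k\ge1$, let $\rho$ be the automorphism of
$X^{\otimes k}\otimes Z$ given by the braid $b_1\cdots b_{k-1}b_k^2$, followed
by $\theta$ in the first factor. The $k$-th power of this braid is the full
twist, so
\begin{equation}\label{rot}
\rho^k=\theta_{X^{\otimes k}\otimes Z}\,(1\otimes\theta_Z^{-1}).
\end{equation}
For simple $X,Z$ let $F_k(X)Z\in V$ be the function $h\mapsto\Tr(h\rho)$, and
extend this bilinearly. The coefficient of $Z'$ in $F_k(X)Z$ is the trace of
$\rho$ on $\Hom(P(Z'),X^{\otimes k}\otimes Z)$. So if $k$ is a power of a prime
$\ell$ and $X$ is simple, then \eqref{rot} gives
\begin{equation}\label{frob}
F_k(X)\equiv T_{\ell'}^{1/k}X^kT_{\ell'}^{-1/k}
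\quad\text{modulo every prime of $\overline\Q$ over $\ell$.}
\end{equation}

\begin{lemma}\label{cable}
For $k$ in a fixed class modulo $M$ and simple $X$, the matrix $F_k(X)$ is a
polynomial in $k$, with algebraic coefficients and constant term
$U^{-k}X^\circ U^k$.
\end{lemma}

\begin{proof}
Let $\vartheta=\Phi^{-1}(\theta)$, which is $\theta_0U$ times a unipotent
element. Since $F_k(X)$ has algebraic entries, it suffices to show that
$F_k(X)Z=\vartheta^{-k}X^\circ(\vartheta^kZ)$. The identity
$(\Delta\otimes\id)(\cR_{21}\cR)=\cR_{32}\cR_{31}\cR_{13}\cR_{23}$ and
cyclicity of traces give
$$
\Phi(X^\circ f)=(\id\otimes X)\big((1\otimes\kappa)\Delta\Phi(f)\big).
$$
So $\Phi(\vartheta^{-k}X^\circ(\vartheta^kZ))$ is the value of the following
tangle diagram. A loop colored by $X$ has $k$ curls and makes $k$ full twists
with an open strand, and a loop colored by $Z$ encircles both.

The open strand and the $Z$-loop are the cores of complementary solid tori.
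The $X$-loop lies on their common boundary, with the surface framing, and links
them $k$ times and once, respectively. Push it into the solid torus around the
$Z$-loop. The two loops become the closure of $\rho$ around the open strand,
which is the diagram of $\Phi(F_k(X)Z)$.

Since $\theta$ need not be a ribbon element, we must also compare rotation
numbers \cite{fy}. All closures and curls are on the right, so in both diagrams
the $X$-loop has writhe $k$ and rotation number $k+1$. The other two components
are unchanged. Hence the values agree.
\end{proof}

The Cartan matrix of $D$ is symmetric, so
$\langle P,Q\rangle=\dim\Hom(P,Q)$ defines a nondegenerate Hermitian form on
$I$, antilinear in the first argument. The adjoint of a module $X$ is $X^*$.
For $a\in(\Z/M)^\times$, let $\sigma_a$ be an automorphism of $\overline\Q$
raising $M$-th roots of unity to the power $a$.

\begin{proposition}\label{galois}
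(i) The character $\sigma_a\chi_x$ depends only on $a$ and $x$. Denoting it by
$\chi_{ax}$, one has $S\epsilon_xS^{-1}=\Pi_x$ and
$S\Pi_xS^{-1}=\epsilon_{-x}$.

(ii) One has $\sigma_a(U)=U^{1/a}$, and
$S_a:=\sigma_a(S)=T^aU^{1/a}T^a=U^{1/a}T^aU^{1/a}$.

(iii) $T$ and $U$ are unitary on $I$, and $\chi_x(X^*)=\overline{\chi_x(X)}$
for every module $X$.
\end{proposition}

\begin{proof}
Choose a Galois number field containing all the numbers involved. By
Chebotarev's theorem, infinitely many of its primes have Frobenius element
$\sigma_a$. Modulo almost all of them,
$X^\ell\equiv\sum\sigma_a(\chi_x(X))\epsilon_x$ and
$F_\ell(X)\equiv U^{-a}X^\circ U^a$, where $\ell$ is the residue
characteristic. So \eqref{frob} gives
\begin{equation}\label{conj}
\Pi_{ax}=U^aT^{1/a}\,\epsilon_x\,T^{-1/a}U^{-a}.
\end{equation}
Taking $a=\pm1$ we get (i), and also $UTU=TUT$.

Note that if $y=\sum y_x\epsilon_x$ commutes with $\Pi_0$ on $I$, then $y$ is a
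scalar. Indeed, $SyS^{-1}=\sum y_x\Pi_x$ then commutes with $\epsilon_0$. So it
preserves $\C R$, while all $\Pi_xR\ne0$.

Now apply $\sigma_a$ to the equation $\Pi_0=UT\epsilon_0T^{-1}U^{-1}$, and
compare with \eqref{conj} for $1/a$. We find that $\sigma_a(U)U^{-1/a}$
commutes with $\Pi_0$. Taking the adjoint of the same equation, we find that
$UU^\dagger$ does too. Both elements fix $R$, so both equal $1$. This gives
(ii) and unitarity. Finally, $\epsilon_x=S^{-1}\Pi_xS$ is self-adjoint and
nonzero on $I$, which gives the last claim.
\end{proof}

Put $t=T_p$, $u=U_p$, $T'=T_{p'}$, $U'=U_{p'}$. We identify
$\Omega=(\Z/q)^\times$ with the group of units modulo $M$ which are $1$ modulo
$M'$.

\begin{proposition}\label{split}
The operators $t,u$ commute with $T',U'$.
\end{proposition}

\begin{proof}
Conjugation by $S_aS_b^{-1}$ sends $T,U$ to $T^{c^2},U^{1/c^2}$, where $c=a/b$.
We work modulo the center of the group $\langle T,U\rangle$. Then
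$G_c=S_aS_b^{-1}$ depends only on $c$, and is multiplicative in $c$. Let
$t_*=U'tU'^{-1}$. For $a,b\in\Omega$, the equation $S_a=G_{a/b}S_b$ reads
$$
u^{1/a}\,t_*^{a-b}\,u^{-1/b}=t^{a(a-b)/b}\,G_{a/b}.
$$
Eliminating $t_*$ from the cases $(a,b)=(3,2)$ and $(2,1)$, we get
$u^{1/6}t^{3/2}u^{-2/9}=t^2G_{4/3}$. The case $(6,9/2)$ is the same equation
with $t_*$ on the left. So $t_*=t$, i.e., the commutator of $U'$ and $t$ is
central. As their orders are coprime, it is trivial. Conjugating by $S$, we see
that $T'$ commutes with $u$.
\end{proof}

Thus $S=sS'$, where $s=tut$ and $S'=T'U'T'$, and conjugation by $s$
interchanges $t$ and $u$. For $b\in\Omega$ put
$s_b=\sigma_b(s)=t^bu^{1/b}t^b=u^{1/b}t^bu^{1/b}$. For a set $\cX$ of blocks,
$\Pi_\cX$ and $\epsilon_\cX$ denote sums over $\cX$.

\begin{proposition}\label{osima}
If $\Pi_\cX$ commutes with $U_\ell$, then $\epsilon_\cX$ is integral at $\ell$.
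In particular, $u$ is integral away from $p$, and $U'$ is integral at $p$.
\end{proposition}

\begin{proof}
Otherwise there are a prime $\mathfrak l$ over $\ell$ and a number
$c\in\mathfrak l$ such that $X=c\epsilon_\cX$ is $\mathfrak l$-integral and
nonzero modulo $\mathfrak l$. Let $k=\ell^i$, with $i$ large and sufficiently
divisible. Then \eqref{frob} holds for this $X$ modulo $\mathfrak l$, so
$F_k(X)\equiv0$. On the other hand, by Lemma \ref{cable} and \eqref{conj},
$$
F_k(X)\equiv cU_{\ell'}^{-1}\Pi_\cX U_{\ell'}=cU^{-1}\Pi_\cX U=TXT^{-1},
$$
a contradiction. For the last claim, apply this to the eigenspaces of $t$ and
of $T'$.
\end{proof}

Fix a prime $\fp$ of $\overline\Q$ over $p$, and let $\cB$ be the set of blocks
$x$ with $\chi_x\equiv\dim$ modulo $\fp$.

\begin{proposition}\label{block}
$\Pi_\cB$ commutes with $u$. The set $\cB$ does not depend on $\fp$, and $T'=1$
on the blocks in $\cB$.
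\end{proposition}

\begin{proof}
The element $\epsilon_\cB$ is a primitive idempotent of the $\fp$-adic
completion of the Grothendieck ring, and its coordinates are rational $p$-adic
integers. Choose a module $X\equiv\epsilon_\cB$ modulo $p$. Then
$X^k\to\epsilon_\cB$ as $k=p^i\to\infty$.

Let $Z,Z'$ be simple modules with different eigenvalues of $t$. By \eqref{rot},
the eigenvalues of $\rho$ on $\Hom(P(Z'),X^{\otimes k}\otimes Z)$ are roots of
unity of order divisible by $k$. But $\rho$ is defined over a finitely
generated field $F$ independent of $k$. So the dimension of this space is
divisible by $[F(\zeta_k):F]$, which tends to $0$ $p$-adically. Thus
$\epsilon_\cB$ commutes with $t$, i.e., $\Pi_\cB$ commutes with $u$.

By Proposition \ref{osima}, $\cB$ is the smallest set containing $0$ with this
property. This implies the other claims.
\end{proof}

From now on, $\equiv$ means congruence {\bf modulo every prime over $p$},
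unless a prime is specified.

Call a block $x$ \emph{simple} if it is a matrix algebra, and let $W_x$ be its
simple module. For any $Z\in V$, let $\langle W_x,Z\rangle$ be the coefficient
of $W_x$ in $Z$.

\begin{proposition}\label{simple}
A block $x$ is simple if and only if $\epsilon_x\in I$. In particular, $0$ is
simple. There are numbers $\mu$ and $d_x$, with $|\mu|=1/n$ and $d_0=1$, such
that for simple $x$,
\begin{equation}\label{sw}
\langle W_x,SZ\rangle=\mu d_x\chi_x(Z),\qquad
SW_x=\mu d_x\sum_Z\chi_x(P(Z))Z,\qquad d_x\chi_x(W_0)=\dim W_x,
\end{equation}
\begin{equation}\label{eps}
\epsilon_x=\frac1{C_x}\sum_Z\overline{\chi_x(P(Z))}Z,\qquad
C_x:=\sum_Z\overline{\chi_x(P(Z))}\chi_x(Z)=\frac{n^2}{|d_x|^2}
=\frac1{\langle\epsilon_x,\epsilon_x\rangle}.
\end{equation}
Moreover, $|d_x|\ge1$, $\sigma_a(d_x)=d_{ax}$, and $n/(md_x)$ is an algebraic
integer.
\end{proposition}

\begin{proof}
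If $P$ is projective, then the action of $\Phi(P)$ on any module $X$ factors
through the projective module $X\otimes P\otimes P^*$. So if $\epsilon_x\in I$,
then all modules in $x$ are projective. Conversely, if $x$ is simple, then
$S\epsilon_x=\Pi_xS1$ is a nonzero multiple $\mu d_xW_x$ of $W_x$, so
$\epsilon_x\in I$.

The first formula in \eqref{sw} follows from $\Pi_xS=S\epsilon_x$. As $S$ is
unitary and $\overline S=S^{-1}$, we have
$\langle P,SQ\rangle=\langle Q,SP\rangle$ for projective $P,Q$. This gives the
rest of \eqref{sw}. Then \eqref{eps} follows from
$\epsilon_x=\mu d_x\overline{SW_x}$ and $\chi_x(\epsilon_x)=1$. Clearly
$C_x\le C_0=n^2$. The ratio $\sigma_a(d_x)/d_{ax}$ is positive by \eqref{sw},
and has absolute value $1$ by \eqref{eps}.

The element $\cS(\theta)\theta^{-1}$ is central and grouplike, so it is
proportional to $\Phi(Y)$ for a 1-dimensional module $Y$. The linear map
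$X\mapsto X^*$ therefore conjugates $T$ to a multiple of $TY^\circ$, and it
commutes with $U$ by Proposition \ref{galois}. As $W_0$ is a multiple of $SR$,
we see that $W_0^*$ is a multiple of $Y^\circ SY^\circ R=Y^\circ Y^*SR$. Thus
$W_0^*=Y^*\otimes W_0$, and by \eqref{sw}, $d_x/\overline{d_x}$ is a root of
unity. So $(n/d_x)^2$ is $C_x$ times a root of unity. Finally, $m^2$ divides
$C_x$ by Lemma \ref{cover}(i).
\end{proof}

Applying $\sigma_b$ to \eqref{sw}, we get, for $b\in\Omega$ and $Z\in V$,
\begin{equation}\label{torus}
\langle W_x,s_bZ\rangle=\omega(b)\langle W_{bx},sZ\rangle,\qquad
\omega(b):=\sigma_b(\mu)/\mu .
\end{equation}

\begin{lemma}\label{ind}
(i) If $\epsilon_x$ has a nonzero restriction to $K$ or to $K^*$, then
$\theta_x=\theta_0$.

(ii) One has $\omega=1$. For every $K$-module $X$, the number
$\nu(X)=\frac1n\dim(t\Ind_K^DX)$ is a nonnegative integer, and
$\nu(\beta^{-1})=1$.
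\end{lemma}

\begin{proof}
(i) We have $\Phi(f)=\sum f(\kappa h_jh^i)h^jh_i$. Let $v$ be the generator of
$\Ind_K^D\beta^{-1}$. Then $\Phi(f)v=\sum f(lh_j)h^jv$, which is nonzero if
$f|_K\ne0$. Also $\theta^{-1}v=l^{-1}v$, so $\theta$ is a scalar on this module.
Taking $f=\epsilon_x$ and $f=\epsilon_0$, we see that this scalar is
$\theta_x=\theta_0$. For $K^*$, use the right module induced from the character
$l^{-1}$ of $K^*$. There $v\Phi(f)=\sum f(\beta h^i)vh_i$ and
$v\theta^{-1}=v\beta^{-1}$.

(ii) We have just shown that $\nu(\beta^{-1})=1$. On $\Ind X=K^*\otimes X$, the
central element $\theta^{-1}$ acts by
$f\otimes v\mapsto\sum f\beta^{-1}\cS(h^i)\otimes h_il^{-1}v$. Let $r=r_K$, and
let $\varphi(h)=\beta^{-1}(h_{(1)})\cS^{-1}(h_{(2)})$, an antiautomorphism of
$K$. Using $lr=r$, we get
$$
\Tr(\theta^{-k}|_{\Ind X})
=X\big(\varphi(r_{(k)})l^{-1}\cdots\varphi(r_{(1)})l^{-1}\big)
=\beta(l)^kX'(r_{(1)}\cdots r_{(k)}),
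$$
where $X'=X\circ\varphi$ is again a character. The last factor is $n$ times the
trace of a cyclic permutation on the image of $r$ in $X'^{\otimes k}$. As
$t=T^{-k}$ for some $k\ge1$, it follows that $\nu(X)$ is an algebraic integer.

By (i) and the projection formula, $u\Ind X=\Ind X$. Also $u$ preserves
dimensions. Hence, by \eqref{sw} and \eqref{torus},
$$
n\sigma_b(\nu(X))=\dim(s_b\Ind X)=\mu^{-1}\langle W_0,s_{1/b}S\Ind X\rangle
=\omega(1/b)\,n\nu(X).
$$
Taking $X=\beta^{-1}$ gives $\omega=1$, and then $\nu(X)\in\Z$ for all $X$. The
average of the conjugates of a $q$-th root of unity is at least $-1/(p-1)$, so
$\nu(X)\ge-\dim X/(p-1)$. For simple $X$ we have $\dim X\le\sqrt n<p-1$, so
$\nu(X)\ge0$.
\end{proof}

\begin{proposition}\label{alpha}
All blocks in $\cB$ are simple. For $x,y\in\cB$ put
$\Sigma_{xy}=p\langle W_x,sW_y\rangle$ and $\alpha_x=\Sigma_{x0}$. Then $\Sigma$
is a symmetric matrix over $\Z[\zeta_q]$, the $\alpha_x$ are rational integers
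prime to $p$, $0<\alpha_0<p$, and
$$
\sigma_b(\Sigma_{xy})=\Sigma_{bx,y}=\Sigma_{x,by},\qquad
d_x\equiv\alpha_x/\alpha_0,\qquad
\Sigma_{xy}\equiv\alpha_x\alpha_y/\alpha_0.
$$
\end{proposition}

\begin{proof}
Let $\alpha=psW_0=p\mu S'^{-1}R$. Like $S$, the operators $s_b$ are symmetric
on $I$, so $\alpha$ is rational by \eqref{torus}. Since $|p\mu|=1/(2m^2)$, the
number $p\mu$ is integral at one of $\fp,\overline\fp$. Hence $\alpha$ has
integer coordinates, by Proposition \ref{osima}. Next,
$$
\alpha_0/p=\langle W_0,uW_0\rangle=\dim(tR)/n^2=\nu(K)/n>0 .
$$
We have $t\ne1$, for otherwise $S=S'$, and $\mu$ would be integral at $p$. So
$0<\alpha_0<p$. It follows that $p\mu$ is a unit at $p$, and that
$R\not\equiv0$. Thus some projective module $P$ has dimension prime to $p$. For
$x\in\cB$ we get $\chi_x(P)\ne0$, so $\epsilon_x\in I$ and $x$ is simple.

By \eqref{sw},
$psW_y/d_y=p\mu S'^{-1}\sum\chi_y(P(Z))Z\equiv\alpha$. In particular,
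$\alpha_y/d_y\equiv\alpha_0$, so $\alpha_y\ne0$. As $\sum\alpha_y^2=p^2$, the
integer $\alpha_y$ is prime to $p$. The remaining claims follow, using
Proposition \ref{osima} and \eqref{torus}.
\end{proof}

Consequently, for $x\in\cB$ the number $2m/d_x$ is an algebraic integer, whose
conjugates have absolute value at most $2m$. We record two facts about an
algebraic integer $v\in\Q(\zeta_M)$.

(A) If $v$ is fixed by $\Omega$ and $v\equiv0$, then $p$ divides $v$. So $v=0$
if all its conjugates have absolute value less than $p$.

(B) Let $p-1=je$, and let $v$ be fixed by the subgroup of index $j$ in
$\Omega$. Then $v=\sum n_i\eta_i$, where $n_i\in\Z[\zeta_{M'}]$, and
$\eta_i=\sigma_i(\eta_1)$, $i\in\Omega/\Omega^j$, are the Gaussian periods of
length $e$. Put $\Var(v)=\frac1j\sum_{\{i,i'\}}|n_i-n_{i'}|^2$. Let $v_i$ be the
$j$ conjugates $\sigma_i(v)$, and $v_{\rm av}$ their mean. Then
$$
\sum v_i=-\sum n_i,\qquad
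\sum|v_i|^2=p\sum|n_i|^2-e\Big|\sum n_i\Big|^2,\qquad
\sum|v_i-v_{\rm av}|^2=p\Var(v).
$$
If $v$ is not fixed by $\Omega$, then at least $j-1$ differences $n_i-n_{i'}$
are nonzero. So $\Var\ge1-1/j$ for some conjugate of $v$, and for $v$ itself if
$v\in\Q(\zeta_q)$.

Let $\cB_0=\{x\in\cB:\theta_x=\theta_0\}$, and call the other elements of $\cB$
\emph{generic}. The modules $W_x$, $x\in\cB$, form an orthonormal basis of a
space stable under $t$ and $u$. The group $\Omega$ permutes this basis, and
$\theta_{bx}/\theta_0=(\theta_x/\theta_0)^{b^2}$ by Proposition
\ref{galois}(ii). Let $\Pi^\xi$ be the projection onto the $\xi$-eigenspace of
$t$, and let $\Pi=\Pi^1$.

\begin{lemma}\label{norms}
(i) If $v$ is supported on $\cB_0$, and its sum over each $\Omega$-orbit is
zero, then $\|\Pi\Sigma v\|^2\le p\|v\|^2$.

(ii) If $x$ is generic, then $\sum_{y\in\cB_0}|\Sigma_{xy}|^2\le2p$.
\end{lemma}

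\begin{proof}
Let $[b]W_x=W_{bx}$. For $b\in\Omega$ we have
$\Pi u^b\Pi=\Pi s_{1/b}\Pi=[b]\Pi s\Pi$. Hence
$$
(\Pi s\Pi^\xi)(\Pi s\Pi^\xi)^\dagger=\frac1q\sum_{b\in\Z/q}\xi^{-b}\Pi u^b\Pi
=N+G\,\Pi s\Pi,\qquad G=\frac1q\sum_{b\in\Omega}\xi^{-b}[b],
$$
where $\|N\|\le1/p$. The operator $\Pi s\Pi$ preserves the $\Omega$-invariants
and their orthogonal complement. For $\xi=1$, $G$ vanishes on the complement,
which gives (i). For $\xi\ne1$, the eigenvalues of $qG$ are Gauss sums. So
$\|G\|\le1/p$ on the invariants, and $\|G\|\le1/\sqrt p$ on the complement. By
(i), $\|G\,\Pi s\Pi\|\le1/p$, which gives (ii).
\end{proof}

\begin{proposition}\label{orbits}
There are two distinct $\Omega$-orbits $O\subset\cB_0$ such that $j=|O|$
divides $p-1$, $j>2\sqrt p$, and $j\alpha_y\equiv\pm\alpha_0$ for $y\in O$.
\end{proposition}

\begin{proof}
We obtain one orbit from each of the Hopf subalgebras $L=K$ and $L=K^*$ of $D$.

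1. Double duality on $\Rep(L)$ is conjugation by a 1-dimensional module. So for
a suitable 1-dimensional module $\gamma_0$, the function
$\tau(Q)=\dim\Hom(Q,\gamma_0)$ on projective modules satisfies
$\tau(QX)=\tau(XQ)$. This pairing between $K_0(L)$ and the Grothendieck ring
$\Gr(L)$ is perfect, with dual bases $P(Z)$ and ${}^*Z\gamma_0$.

Let $\mathcal O$ be the ring of Witt vectors of $\overline{\mathbb F}_p$.
Restrictions of $D$-modules are central in $\Gr(L)$, so we may put
$\Lambda_\cB=\epsilon_\cB(\Gr(L)\otimes\mathcal O)$. A projective $D$-module of
dimension prime to $p$ is invertible in $\Lambda_\cB$. So the map
$\epsilon_\cB(K_0(L)\otimes\mathcal O)\to\Lambda_\cB$ is onto, and it is
bijective as the ranks agree. Thus $\Lambda_\cB$ is a symmetric order with form
$\tau$. Its Casimir operator is $\Cas(Q)=\sum_ZP(Z)\,Q\,{}^*Z\gamma_0$.

2. Let $x\in\cB$ and $\Lambda_x=\epsilon_x(\Gr(L)\otimes\C)\ne0$. For
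$Q\in\Lambda_x$, the element $\Ind_L^DQ$ lies in $\epsilon_x(K_0(D)\otimes\C)$.
This space is spanned by $\sum\overline{\chi_x(Z)}P(Z)$, whose character is
$C_x\epsilon_x$. By Frobenius reciprocity, the coefficient of $P(\C)$ in
$\Ind Q$ is $\tau(Q\gamma_0)$. So the character of $\Ind Q$ is
$C_x\tau(Q\gamma_0)\epsilon_x$.

On the other hand, a composition series of the bimodule $L^*$ shows that
$(\Ind Q)|_L=L^*\otimes Q$ has class $\sum_ZP'(Z)\,Q\,{}^*Z$, where $P'(Z)$ is
the injective hull. Up to a 1-dimensional factor, the Nakayama permutation is
double duality (\cite{n2}, Section 1). So $P'(Z)=\gamma_1P(Z)\gamma_2$ for fixed
1-dimensional modules $\gamma_1,\gamma_2$. Therefore
$$
\gamma_1\Cas(\gamma_2Q)\gamma_0^{-1}=C_x\tau(Q\gamma_0)\epsilon_x .
$$
Thus the ideal $\Cas(\Lambda_x)$ of the center of $\Lambda_x$ is spanned by an
invertible element. By Higman's separability criterion, $\Lambda_x$ is a matrix
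algebra. On it, $\tau=\Tr/c_x$ and $\Cas=c_x\Tr$ for some number $c_x$, and the
last equation shows that $c_x^2/C_x$ is a root of unity. In particular, $c_x/p$
is a unit at $p$. Note that $c_0=n$ and $\sigma_a(c_x)=c_{ax}$.

3. Let $\iota\in\Lambda_\cB$ be a primitive idempotent of dimension $1$. Then
$\Lambda=\iota\Lambda_\cB\iota$ is a local order, self-dual under $\tau$. Let
$\Lambda'\supset\Lambda$ be a maximal order, and $\mathfrak r$ its radical. The
fraction field of $\mathcal O$ and its finite extensions have trivial Brauer
groups, so $\Lambda'$ is a product of matrix rings, of sizes $m_i$, over totally
ramified extensions of $\mathcal O$.

The trace of a nonunit of such an extension is divisible by $p$. Hence
$\tau(\mathfrak r)\subset\mathcal O$, so $\mathfrak r$ lies in the dual of
$\Lambda'$, which lies in $\Lambda$. By duality, the length of
$\Lambda'/\Lambda$ is at most that of $\Lambda/\mathfrak r$. The latter is at
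most $1+\sum\binom{m_i}2$, as $\Lambda$ is local. Thus
$\sum m_i^2\le2+\sum(m_i^2-m_i)$, i.e., $\sum m_i\le2$.

Since $\tau(\iota)\in\mathcal O$ and $1/n\notin\mathcal O$, there are exactly
two factors. They correspond to $0$ and to one more orbit $O$, which lies in
$\cB_0$ by Lemma \ref{ind}(i). From $\tau(\iota)=1/n+\sum_{y\in O}1/c_y$ we get
$$
c_y/n\equiv-j\pmod{\fp},\qquad j=|O|.
$$
So $j$ is prime to $p$, and hence divides $p-1$. The idempotent $\iota^*$ is
conjugate to $\iota$, so $-O=O$. Therefore
$C_y/n^2=c_yc_{-y}/n^2\equiv j^2$ modulo $\fp$. By Proposition \ref{alpha},
$j\alpha_y\equiv\pm\alpha_0$.

4. Suppose $j=1$. Applying (A) to $2m/d_y\mp2m$, we get $d_y=\pm1$, so
$|c_y|=n$. Now $\Cas(1)$ is the class of a module of dimension $n$, with
constituent $\gamma_0$. In the irreducible representation $\varrho$ of
$\Lambda_y$ it acts by $c_y\dim\varrho$. Hence $\dim\varrho=1$, and
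$\varrho(\gamma_0)=c_y/n\equiv-1$ modulo $\fp$. But $\varrho(\iota)=1$ implies
that $\varrho\equiv\dim$ modulo $\fp$, a contradiction.

So $j\ge2$, and $2m/d_y$ is congruent, but not equal, to $\pm2mj$. If it is
fixed by $\Omega$, then (A) gives $2m(j+1)\ge p$. If not, then (B) gives
$4m^2j\ge p(1-1/j)$. In both cases $j\ge p/(4m^2)-2>2\sqrt p$.

5. Let $y$ belong to the orbit obtained from $K^*$. By step 2, $\chi_y$ is
nonzero on some module $X$ induced from $K^*$. Then
$\chi_y(X)\epsilon_y=\epsilon_yX$ restricts to zero on $K$, since $X$ is free
over $K$ and $\dim\epsilon_y=0$. So the two orbits are distinct.
\end{proof}

Denote these orbits by $O,O'$. Choose the sign $\delta$ so that
$\alpha_0+\delta j\alpha_y\equiv0$, and put $w=W_0+\delta\sum_{y\in O}W_y$.
Primed letters will refer to $O'$. Let $\cN=\cB_0\setminus(O\cup O')$ and
$e=(p-1)/j$. Then $e<\sqrt p/2$.

\begin{proposition}\label{rows}
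Let $y\in O$. The following statements hold, and also hold with $O$ and $O'$
interchanged.

(i) One has $sw=w$, $j=j'$, $\alpha_y=\delta$ and $\alpha_0=p-j$.

(ii) For $x\in\cB_0$, the number $\Sigma_{xy}$ is irrational exactly when
$x\in O'$.

(iii) There are $(p-1)j$ generic blocks $x$. For each of them $\alpha_x=\pm1$,
and $\Sigma_{xy}=\delta\alpha_x\eta_{i(x)}$ for some $i(x)\in\Omega/\Omega^j$.

(iv) For $z\in\cN$, the number $d_z$ is a rational integer, and
$\Sigma_{xz}=\alpha_xd_z$ for all generic $x$. Moreover,
$\sum_{z\in\cN}d_z^2=e$.
\end{proposition}

\begin{proof}
By Proposition \ref{alpha}, $v=sw=s^{-1}w$ is an $\Omega$-invariant integer
vector, with $\|v\|^2=j+1\le p$. An orbit on which $t^p\ne1$ has more than $p$
elements, so $t^pv=v$. The number $\langle v,t^bv\rangle=\langle w,sw\rangle$
does not depend on $b\in\Omega$. So $\|\Pi^\xi v\|$ is the same for all $\xi$ of
order $p$. Suppose it is nonzero. Then $\Pi^\xi v=\pm W_x$ and
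$\|\Pi v\|\le1$, and
$$
\pm\Pi\Sigma W_x=\sum_{b=0}^{p-1}\xi^{-b}\Pi u^bw=w-\Pi v .
$$
This vanishes at some point of $O'$, whereas $\Sigma$ has no zero entries. So
$tv=v$. Hence $uw=w$ and $sw=w$, that is,
\begin{equation}\label{trace}
\textstyle\delta\sum_{y\in O}\Sigma_{xy}=pw_x-\alpha_x .
\end{equation}

For $x=0$ this gives $\delta j\alpha_y=p-\alpha_0$, so
$0<\delta\alpha_y<\sqrt p$, and similarly for $O'$. So for $x\in O'$ the sum
\eqref{trace} is not divisible by $j$, and $\Sigma_{xy}$ is irrational. Apply
Lemma \ref{norms}(i) to an orthonormal basis of the vectors on $O$ with zero
sum. We get $\sum_{x\in\cB_0}\Var(\Sigma_{xy})\le j-1$, so by (B) at most $j$ of
these numbers are irrational. By symmetry $j=j'$. Thus (ii) holds, and the last
inequality is an equality. For $x\in O$, \eqref{trace} now shows that $j$
divides $p-\delta\alpha_y$. So $\delta\alpha_y=1$, proving (i). Note that
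$1/\alpha_0\equiv e$.

Let $x$ be generic, and $\Sigma_{xy}=\sum n_i\eta_i$. By \eqref{trace},
$\sum n_i=\delta\alpha_x$, so
$$
\sum_{y\in O}|\Sigma_{xy}|^2=p\sum n_i^2-e\alpha_x^2
\ge|\alpha_x|(p-e|\alpha_x|).
$$
The same holds for $O'$. The right hand side exceeds $p$ for
$2\le|\alpha_x|\le\sqrt{2p}$. So Lemma \ref{norms}(ii) forces $\alpha_x=\pm1$,
and then it forces the odd number $\sum n_i^2$ to be $1$. By unitarity of $s$,
$\sum_{x\in\cB}\Var(\Sigma_{xy})=p(j-1)$. Each generic block contributes $1-1/j$
to this sum, which gives (iii).

Lemma \ref{norms}(ii) now gives $\sum_{z\in\cN}|\Sigma_{xz}|^2\le2e$. This sum
includes all conjugates of $\Sigma_{xz}$. So this number has degree less than
$p$, and it is rational by (B). Hence $\Sigma_{xz}=\alpha_x\lambda_z$, where
$\lambda_z$ is the absolutely least residue of $e\alpha_z$. It follows that
$\Sigma(W_z-W_{bz})$ is supported on $\cB_0$, so $bz=z$ by Lemma
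\ref{norms}(i). Applying (A) to $2m\lambda_z/d_z-2m$, we get $d_z=\lambda_z$.
Finally, $\sum_{\cN}\alpha_z^2=p^2-2j-(p-1)j\equiv-j$. So
$\sum\lambda_z^2\equiv e$, and this sum is at most $2e$.
\end{proof}

Put $v=\mu^{-1}\Pi_\cB S'1$. It lies in the same eigenspace of $t$ as the
trivial module $1$, and by \eqref{sw},
\begin{equation}\label{vac}
\textstyle sv=\sum_{x\in\cB}d_xW_x .
\end{equation}

\begin{lemma}
If $t1\ne1$, then Theorem \ref{main}(i) holds with $e=1$.
\end{lemma}

\begin{proof}
In this case $\langle w,sv\rangle=\langle w,v\rangle=0$, so
$1+\delta\sum_Od_y=0$. The ratios $d_{by}/d_y=\chi_y(s^{-1}s_b1)$ are integral
away from $p$ by Proposition \ref{osima}, and they are units at $p$. So $1/d_y$
is an algebraic integer, whence $|d_y|=1$ and $C_y=n^2$.

By \eqref{eps}, the function $\chi_y/\dim$ on simple modules then has absolute
value $1$, and is constant on blocks. So it is multiplicative on constituents
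of tensor products, and defines a central grouplike element. Thus
$W_y=Y\otimes W_0$ with $\dim Y=1$. As $\chi_0(Y)=1$, the self-braiding of $Y$
equals $\theta_y/\theta_0=1$. As $y$ is not fixed by $\Omega$, the order of $Y$
is divisible by $p$. A power of $Y$ therefore generates a Tannakian subcategory
$\Rep(\Z_p)$, to which Lemma \ref{cover}(ii) applies.
\end{proof}

So we may assume that ${\bf t1=1}$. Then $v$ is supported on $\cB_0$.

\begin{proposition}\label{constant}
After possibly interchanging $O$ and $O'$, one has $d_y=\delta e$ for all
$y\in O$.
\end{proposition}

\begin{proof}
Fix $y\in O$ and $y'\in O'$. By \eqref{vac} and Proposition \ref{rows}, for
generic $x$,
\begin{equation}\label{grid}
\frac{\alpha_xd_x}{2m}=A_{i(x)}-B_{i'(x)},\qquad
A_i=\frac{\delta}{2mp}\sum_{c\in\Omega/\Omega^j}\eta_{ci}v_{cy}+{\rm const},
\end{equation}
and $-B$ is given by the same formula for $O'$.

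Every pair $(i,i')$ occurs. Indeed, take vectors with zero sum on $O$ and on
$O'$. Their images under $\Sigma$ are orthogonal, and have disjoint supports in
$\cB_0$ by Proposition \ref{rows}(ii). The matrix $(\eta_{ci})$ is invertible,
so $\sum_xf(i(x))f'(i'(x))=0$ for all functions $f,f'$ with zero sum. Since
$i(bx)=bi(x)$ and $i'(bx)=bi'(x)$, the pairs are therefore equidistributed.

It follows that all $1/(A_i-B_{i'})$ are algebraic integers and units at $p$,
with conjugates of absolute value at most $2m$. Also, $\alpha_xd_x\equiv e$, so
$A_i-A_k\equiv0$, and $\sigma_b(A_i-A_k)=A_{bi}-A_{bk}$. Hence the fibers of $A$
are the cosets of a subgroup. If $A$ takes $k_A$ values, then their differences
lie in a field with ramification index $k_A$ at $p$. So they are divisible by
$p^{1/k_A}$ at $p$. The same holds for $B$.

Suppose that $k_A,k_B\ge2$, and let $\varepsilon=1/k_A+1/k_B$. Assign the charge
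$c(z)=1/k_A$ to each value $z$ of $A$, and the charge $-1/k_B$ to each value of
$B$. For an absolute value on $\Q(\zeta_M)$ extending a standard one on $\Q$,
put
$$
\mathsf E=\sum_{z\ne z'}c(z)c(z')\log|z-z'| .
$$
We estimate $\mathsf E$ in three cases.

1. Over $p$, the above shows that $\mathsf E\le-\frac\varepsilon2\log p$.

2. Over another prime, $|A_i-B_{i'}|\ge1$. So replacing $\log$ by
$\max(\log,0)$ does not decrease $\mathsf E$. As the total charge is zero, the
new sum equals
$$
-\int_1^\infty\sum_{|z-z'|\le\lambda}c(z)c(z')\,\frac{d\lambda}\lambda ,
$$
where $z=z'$ is allowed. The condition $|z-z'|\le\lambda$ is an equivalence
relation, so the inner sum is a sum of squares. Hence $\mathsf E\le0$.

3. At an infinite place, spread each charge uniformly over a circle of radius
$1/(4m)$. The mean of $\log|z-z'|$ over two such circles is at least its value
at the centers. Equality holds if the open discs are disjoint, which is the case
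for charges of opposite signs. The logarithmic kernel is negative semidefinite
on measures of total mass zero. So $\mathsf E\le\varepsilon\log(4m)$.

The product formula now gives $\sqrt p\le4m$, a contradiction.

So we may assume that $B$ is constant, i.e., that $v$ is constant on $O'$. By
Proposition \ref{rows}(ii), $pd_y=\sum_{x\in\cB_0}\Sigma_{xy}v_x$ is then
independent of $y\in O$. Thus $d_y$ is fixed by $\Omega$, and it remains to apply
(A) to $2m\delta e/d_y-2m$.
\end{proof}

For a set $\cX$ of blocks, let $\cD=\cD(\cX)$ be the category of modules $Z$ with
$\chi_x(Z)=\dim Z$ for all $x\in\cX$. Since $|\chi_x|\le\dim$, it is a tensor
subcategory, closed under subquotients and extensions. Suppose that it contains
a nonzero projective module. Then it contains the projective covers of its
objects, so it is a union of blocks. Let $R_\cD$ be the character of their sum,
and $\dim\cD$ its dimension. Then $R_\cD/\dim\cD=\epsilon_{\overline\cX}$, where
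$\overline\cX\supset\cX$ is the set of $x$ with $\chi_x=\dim$ on $\cD$. By
Proposition \ref{simple} all such $x$ are simple, and taking norms gives
\begin{equation}\label{index}
\textstyle n^2/\dim\cD=\sum_{x\in\overline\cX}|d_x|^2 .
\end{equation}

\begin{lemma}\label{small}
Let $\cD_1=\cD(\cN)$. Then $\overline\cN=\cN$ and $\dim\cD_1=n^2/e$. The simple
modules in $\cD_1$ fixed by $t$ have dimension less than $p/3$. Moreover,
$\delta=1$ and $W_0\in\cD(\cN\cup O)$.
\end{lemma}

\begin{proof}
Let $Z$ be simple with $tZ\ne Z$. Then $\Pi S'Z=0$, so Proposition
\ref{rows}(iv) gives $\langle W_z,SZ\rangle=d_z\langle W_0,SZ\rangle$ for
$z\in\cN$. Thus $Z\in\cD_1$. Since $R=S'\alpha/(p\mu)$, the blocks with $t\ne1$
have total dimension
$$
\langle(1-\Pi)R,(1-\Pi)R\rangle=(n/p)^2(p-1)j=(n^2/e)(1-1/p)^2 .
$$
So the sum \eqref{index} for $\cD_1$ is less than $e+1$. As $\cN$ contributes
$e$, and any other block contributes at least $1$, we get $\overline\cN=\cN$ and
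$\dim\cD_1=n^2/e$. The remaining blocks of $\cD_1$ then have total dimension
less than $2n^2/p=8m^4p<p^2/9$.

By the displayed formula, one of the $(p-1)j$ generic modules $W_x$ has
dimension at most $n/p<p$. As $\dim W_x\equiv d_x\dim W_0$, it follows that
$\dim W_0$ is prime to $p$. By \eqref{eps}, the coefficient of $W_0$ in
$n^2\epsilon_\cN$ is congruent to $e\dim W_0$, so it is nonzero. Hence
$W_0\in\cD_1$, and $\dim W_0<p/3$.

For $y\in O$, the number $\chi_y(W_0)=\dim W_y/(\delta e)$ is a rational integer
congruent to $\dim W_0$, and of no larger absolute value. So it equals
$\dim W_0$.
\end{proof}

Let $\cX=\cN\cup O$ and $\cD=\cD(\cX)$, and let $\cE$ be the centralizer of
$\cD$. We use Shimizu's theorem \cite{s}: in a nondegenerate braided finite
tensor category, the dimensions of a tensor subcategory and of its centralizer
multiply to that of the whole category. Thus $\dim\cE=n^2/\dim\cD$.

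\begin{lemma}\label{corr}
The category $\cE$ is semisimple, and $\kappa$ acts trivially on it. Its simple
objects can be labelled $E_x$, $x\in\overline\cX$, so that $W_x=E_x\otimes W_0$.
If $Z$ is a simple module in a block $x'$, then
$d_x\chi_x(Z)=\chi_{x'}(E_x)\dim Z$. In particular, $\dim E_x=d_x$.
\end{lemma}

\begin{proof}
Any $E\in\cE$ centralizes $W_0$, so $\dim E=\chi_0(E)=\Tr(\kappa|_E)$, and
$\kappa=1$ on $E$. So the quotient of $D$ corresponding to $\cE$ is involutory,
hence semisimple \cite{lr}. Its dual is a semisimple Hopf subalgebra of $D^*$,
over which $D^*$ is free \cite{nz}. Thus $E(r_D)=n^2\dim\Hom(\C,E)$.

The Grothendieck algebra of $\cE$ is semisimple, so Proposition \ref{galois}
gives $SES^{-1}=E^\circ=S^{-1}E^*S$. Then \eqref{reg} gives
$$
\langle W_0,EW_0\rangle=n^{-2}\langle R,E^\circ R\rangle=\dim\Hom(\C,E).
$$
So the projective modules $E\otimes W_0$, for simple $E$, are orthonormal. They
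belong to the blocks in $\overline\cX$, because $E$ centralizes $\cD$. Hence they
are distinct modules $W_x$, and $d_x=\dim E$ by \eqref{sw}. By \eqref{index},
all $x\in\overline\cX$ occur. Finally,
$\langle W_x,SZ\rangle=\langle W_0,E_x^*SZ\rangle
=\chi_{x'}(E_x)\langle W_0,SZ\rangle$.
\end{proof}

We can now finish the proof. For $Z\in V$ put
$$
\phi(Z)=\frac1p\Big(\dim Z+e\sum_{y\in O}\chi_y(Z)\Big)
=\frac{\langle w,SZ\rangle}{p\mu}=\frac{\langle w,S'Z\rangle}{p\mu}.
$$
Let $Z\in\cD_1$ be simple. If $tZ\ne Z$, then $\phi(Z)=0$. Otherwise $\dim Z$ is
prime to $p$, by Lemma \ref{small}. The number $p\phi(Z)/\dim Z$ is an algebraic
integer by Lemma \ref{corr}. It is fixed by $\Omega$ and congruent to $1+je=p$,
and its conjugates have absolute value at most $p$. By (A), it is zero or has
absolute value $p$, and in the second case $Z\in\cD$. Therefore
$$
\dim\cD=\phi(R_{\cD_1})=\dim\cD_1/p=n^2/(ep).
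$$
Since $\sum_{x\in\cX}d_x^2=e+je^2=ep$, we get $\overline\cX=\cX\subset\cB_0$. So
every $E_x$ has twist $\theta_x/\theta_0=1$. Thus $\cE$ is symmetric, and the
Drinfeld element $\kappa\theta^{-1}$ acts trivially on it. By Deligne's theorem
\cite{de}, $\cE=\Rep(\Gamma)$ for a group $\Gamma$ of order $ep$.

As $e<p$, the group $\Gamma$ has a normal subgroup $\Z_p$. It also has an
irreducible representation $E_y$ of dimension $e$, which must be induced from
$\Z_p$. So $\Gamma/\Z_p$ acts faithfully on $\Z_p$, and
$\Gamma=\Z_p\rtimes\Z_e$. The squared braiding of $\pi$ with $E_x$ is
$\chi_x(\pi)$. This is a root of unity of order prime to $p$, congruent to $1$,
so it equals $1$. No nontrivial power of $\pi$ lies in $\cE$, since $\kappa=1$ on
$\cE$. By Lemma \ref{cover}(ii), $\cE$ embeds in $\Rep(D(H))$. There it is
contained in its centralizer, so $(ep)^2$ divides $(mp)^2$. This proves Theorem
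\ref{main}(i).

The corresponding quotient of $D(H)$ is a twist of $\C[\Gamma]$. Twists are
classified by subgroups with a nondegenerate 2-cocycle \cite{mo}, and all
subgroups of $\Gamma$ have trivial Schur multiplier. So this quotient is
$\C[\Gamma]$. The images of $H$ and $H^*$ in it are the group algebras of two
subgroups with product $\Gamma$, and one of them contains $\Z_p$. This proves
Theorem \ref{main}(ii).

\begin{proof}[Proof of Corollaries \ref{c1} and \ref{c2}]
The group $\Gamma$ has a character of some prime order $\ell$, and $\ell=p$ if
$e=1$. In both corollaries, $\ell^2$ does not divide $\dim H$. This character is
a 1-dimensional $D(H)$-module $(\gamma,g)$ with self-braiding $\gamma(g)=1$.

Suppose that $\gamma$ and $g$ are both nontrivial. Then
$\{h:\gamma\rightharpoonup h=h\}$ is a coideal subalgebra of dimension
$\dim H/\ell$ containing $g$. It is free over $\C\langle g\rangle$ by \cite{nz},
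which is impossible. So one of $\gamma,g$ is trivial, and the other is central
of order $\ell$. This proves Corollary \ref{c1}.

For Corollary \ref{c2}, we may replace $H$ by $H^*$ \cite{lr}, and so assume that
$g\ne1$. By induction on $m$, the Hopf algebra $H/(g-1)$, of dimension $mp/\ell$,
is semisimple. It is a direct factor of the algebra $H$. So the trivial
$H$-module is projective, and $H$ is semisimple. The last claim of the corollary
follows by induction, starting from \cite{zly}.
\end{proof}

\section{Acknowledgments}

Several ingredients adapt earlier ideas. The modular group action for
factorizable Hopf algebras is due to Lyubashenko and Majid \cite{lm}, and its
relation to projective characters and simple projective modules is studied in
\cite{cw} and \cite{gr}. In the semisimple case, traces of rotations are used in
\cite{ksz} and \cite{ns}, the relations of Proposition \ref{galois} go back to
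\cite{cg}, and the numbers $c_x$ are Ostrik's formal codegrees \cite{o}. The
idempotent $r_L/\dim L$ is used by Larson and Radford, and in \cite{zly}.
Proposition \ref{osima} is an analogue of Osima's theorem on block idempotents.
Propositions \ref{orbits} and \ref{rows} follow the theory of Brauer trees and
exceptional characters. The spreading of charges in Proposition \ref{constant}
is Onsager's device from electrostatics.

\end{document}
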